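\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bU}{\mathbf U}
\newcommand{\im}{\operatorname{im}}

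\title[Lovelock and Horndeski gravity]{The Cauchy problem for Lovelock and
Horndeski gravity at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study generally covariant Lagrangian theories of a metric and scalar fields with
second order field equations, without a weak coupling assumption. Under
gauge-invariant hyperbolicity conditions on the data, we prove that there is a unique
maximal globally hyperbolic development, and that it is causal with respect to the cones
of the physical characteristic polynomial. For analytic solutions we prove a converse:
if this polynomial is not hyperbolic, the Cauchy problem is ill-posed in every gauge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a Lorentzian metric on a manifold of dimension $d=n+1\ge4$, let
$\phi^1,\dots,\phi^k$ be scalar fields ($k\geq 0$), and write $\Phi=(g,\phi)$. Consider an action
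\begin{equation*}
S=\int L\,d\mathrm{vol}_g,\qquad
\delta S=\int\big(E^{\mu\nu}\delta g_{\mu\nu}+E_A\,\delta\phi^A\big)\,d\mathrm{vol}_g,
\end{equation*}
where the scalar $L$ is built from $\Phi$ and its derivatives, covariantly under all
diffeomorphisms. The field equations are
\begin{equation}\label{E}
E(\Phi)=(E^{\mu\nu},E_A)=0 .
\end{equation}
We assume that $E$ is a smooth function of the $2$-jet $J=j^2\Phi$, defined on an open
invariant set of jets. The main examples are the theories of Lovelock \cite{Lov} ($k=0$)
and Horndeski \cite{Hor} ($d=4$, $k=1$). Covariance implies that every $\Phi$ satisfies
\begin{equation}\label{Noether}
2\nabla_\mu E^{\mu\nu}=E_A\nabla^\nu\phi^A .
\end{equation}

\begin{convention}
Greek indices take the values $0,\dots,n$, and $i,j$ the values $1,\dots,n$. Coordinates are
$(t,x)$, covectors are $\xi=(\tau,\xi')$, and symbols are formed by $\pa\mapsto\xi$.
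The number of components of $\Phi$ is $N=d(d+1)/2+k$. \emph{Class $s$} means
$C^\infty$ if $s=\infty$ and Gevrey of order $s$ if $1<s<\infty$. The theory is
\emph{analytic} if $E$ is analytic in $J$. A jet is \emph{on shell} if $E(J)=0$.
\end{convention}

In general the characteristics of \eqref{E} are not the null cones of $g$. They are the zeros
of a gauge-invariant polynomial $Q(J,\xi)$ whose coefficients involve the curvature. We
show that this polynomial governs the Cauchy problem.

\medskip
\textbf{Main Result.} \emph{(Theorems \ref{main} and \ref{converse} give the precise statements.)
Whatever the size of the couplings, initial data for \eqref{E} have a unique maximal globally
hyperbolic development, causal with respect to the cones of $Q$, in each of two cases:
the data are smooth and the roots of $Q$ are real and of definite type; or the theory is
analytic, the data are Gevrey, and $Q$ is stably hyperbolic. Near an analytic solution of an
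analytic theory at which $Q$ has a non-real root, the Cauchy problem is ill-posed in every gauge.}
\medskip

Choquet-Bruhat \cite{CB} constructed analytic solutions of Lovelock's equations. Reall,
Tanahashi and Way \cite{RTW} showed that hyperbolicity can fail at large curvature.
Papallo and Reall \cite{PR} showed that in harmonic gauge strong hyperbolicity generically
fails even for weak fields. The closest earlier result is that of Kov\'acs and Reall
\cite{KR}. They introduced a modified harmonic gauge and proved local well-posedness at
\emph{weak coupling}, that is, when the principal symbol is a small perturbation of the
Einstein(-scalar) symbol. The puncture gauge formulations of \cite{ACF,Yao} rest on the same
assumption. Reall \cite{Reall} analyzed the gauge-invariant characteristics, computed $Q$ for
Horndeski theories, and proposed its cones as the definition of causality. The domain of
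dependence is discussed qualitatively in \cite[\S5.2]{KR}.

Weak coupling leaves out the cosmological models in which the Horndeski terms are as large
as the Einstein term. It also leaves open whether a loss of hyperbolicity at stronger coupling
is due to the gauge or to the theory. That a suitable gauge exists as long as $Q$ is hyperbolic
is used as a working principle in numerical relativity (see, e.g., \cite{Wae}), but we know of no proof.
As far as we know, the existence of a maximal development with respect to the cones of
$Q$ is new even at weak coupling.

The method comes from Disconzi's work on viscous conformal fluids \cite{Dis}. There, the
characteristic determinant of a reduced system is factored into hyperbolic polynomials,
the system is solved in a Gevrey class, where off-diagonal blocks of a triangular symbol do no harm,
the constraints are recovered afterwards, and causality is read off from the factors. Here the
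determinant is $Q$ times two gauge factors which we are free to choose.

We also borrow the following. The gauge with two auxiliary cones and the bilinear form in Lemma
\ref{symmetrizer} are adapted from \cite{KR}; see \cite{HR} for the general splitting into
gauge, constraint and physical modes. Roots of definite type are a notion from Krein's stability theory
\cite{GLR}. The gluing follows Choquet-Bruhat and Geroch \cite{CBG} and Sbierski \cite{Sb}.
Theorem \ref{converse} is of Lax--Mizohata type (see \cite{Miz,Met05} for determined systems).

Three difficulties are particular to our setting. First, $Q$ may be hyperbolic only on shell.
Second, its cones need not be smooth or close to those of $g$, so Lorentzian causality theory does not apply.
Third, growing modes must satisfy the constraints and must not be pure gauge.

\section{Statement of the results}

Let $W\cong\RR^N$ be the space of variations $(\delta g,\delta\phi)$ at a point. Define
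\[
P(J,\xi)=\frac{\pa E}{\pa(\pa_\alpha\pa_\beta\Phi)}\,\xi_\alpha\xi_\beta:W\to W^*,
\qquad R(\xi)X=(\xi\otimes X+X\otimes\xi,\,0)\in W .
\]
The map $R(\xi)$ is injective for every complex $\xi\ne0$. Since the second variation of $S$ is symmetric,
and since the third derivatives in \eqref{Noether} must cancel, at every jet
\begin{equation}\label{PR}
P^T=P,\qquad R^TP=0,\qquad PR=0
\end{equation}
(see \cite[\S2]{Reall}). The space of physical polarizations is
$\cK(\xi)=\ker P(\xi)/\im R(\xi)$.

For $\xi\neq0$, complete the $d$ columns of $R(\xi)$ by vectors $w_1,\dots,w_{N-d}$ to a
basis of determinant one, and put
\begin{equation}\label{defQ}
Q(J,\xi)=\det\big(\langle P(J,\xi)w_a,w_b\rangle\big).
\end{equation}
By Lemma \ref{factor}, this is a homogeneous polynomial of degree $2(N-2d)>0$. It vanishes exactly
where $\cK(\xi)\ne0$. A change of coordinates multiplies it by a positive number.

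\begin{definition}\label{hyp}
A pair $(J,\nu)$, with $\nu$ a covector, is \emph{hyperbolic} if $Q(J,\nu)\neq0$ and
$\tau\mapsto Q(J,\xi+\tau\nu)$ has only real roots for all real $\xi$. In this case $\Ga(J,\nu)$ is the
component of $\{Q\ne0\}$ containing $\nu$, and the \emph{causal cone} is
$\cC=\{v:\xi(v)\ge0\text{ for all }\xi\in\Ga\}$. A hyperbolic pair is

(i) \emph{definite} if, at every real zero $\xi\ne0$ of $Q$, the form
$\frac{d}{d\tau}P(J,\xi+\tau\nu)|_{\tau=0}$ is positive or negative definite on $\cK(\xi)$;

(ii) \emph{stably hyperbolic} if $(J',\nu)$ is hyperbolic for all on-shell $J'$ near $J$, and
$\cC$ has non-empty interior.

We call $(J,\nu)$ \emph{$s$-admissible} if either $s=\infty$ and the pair is definite, or the theory is analytic,
$1<s\le1+1/(d^3N)$, and the pair is stably hyperbolic.
\end{definition}

Differentiating $PR=0$ shows that the form in (i) is well defined on $\cK(\xi)$. Condition (i) is automatic at
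simple roots, it is open, and it implies (ii); see Lemmas \ref{cones} and \ref{schur}. It holds for the
Einstein-scalar equations, where $\cK(\xi)$ consists of the transverse traceless tensors and the scalars.
It therefore holds at weak coupling.

\begin{definition}
An \emph{initial data set} $\cI=(\Si,\Phi_0)$ consists of an $n$-manifold $\Si$ and a field $\Phi_0$ defined near
$\Si=\{t=0\}$ in $\RR\times\Si$, with $E(\Phi_0)=0$ on $\Si$. It is $s$-admissible if it is of class $s$ and
$(j^2\Phi_0,dt)$ is $s$-admissible at each point of $\Si$.
\end{definition}

Only the $2$-jet of $\Phi_0$ on $\Si$ will matter. The definition includes the usual data: a Riemannian metric, a
second fundamental form, and the values and normal derivatives of $\phi$, subject to the constraints
$R(dt)^TE=0$. Indeed, the Lovelock and Horndeski equations are affine in $\pa_t^2\Phi$. If
$Q(dt)\ne0$, the remaining equations thus determine $\pa_t^2\Phi$ in Gaussian coordinates. We do not,
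however, require $\Si$ to be spacelike for $g$.

\begin{definition}
A \emph{development} of $\cI$ is a solution $(M,\Phi)$ of \eqref{E} with an embedding $\Si\subset M$, all of class $s$,
and a field of cones $\Ga$, such that:

(i) locally $\Ga=\Ga(j^2\Phi,\nu)$, with $\nu$ continuous and $(j^2\Phi,\nu)$ $s$-admissible;

(ii) near each point of $\Si$ the embedding extends to a local diffeomorphism of class $s$ from $\RR\times\Si$,
under which $j^2\Phi=j^2\Phi_0$ and $dt\in\Ga$ on $\Si$.

A locally Lipschitz curve is \emph{causal} if its tangent lies in $\cC\setminus0$ almost everywhere, and $J^\pm$
denote the corresponding future and past. The development is \emph{globally hyperbolic} if every
inextendible causal curve meets $\Si$ exactly once. A \emph{morphism} is a local diffeomorphism of class $s$
which preserves $\Phi$ and $\Ga$ and is the identity on $\Si$.
\end{definition}

\begin{theorem}\label{main}
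Let $\cI$ be an $s$-admissible initial data set. Then:

1) There is a globally hyperbolic development $M$ of $\cI$ into which every globally hyperbolic development of $\cI$
embeds by a unique morphism. It is unique up to isomorphism.

2) $M$ is causal. Namely, let $p\in J^+(\Si)$, and let $\cI'$ be $s$-admissible data which coincide with $\cI$ on an open
set $O\supset J^-(p)\cap\Si$. Then a neighborhood of $J^-(p)\cap J^+(\Si)$ embeds by a morphism into the maximal development of $\cI'$.
\end{theorem}

For Einstein's equations $\cC$ is the light cone, and this is the theorem of \cite{CBG}.

The hypothesis is easy to test in cosmology. For a Friedmann--Lema\^itre--Robertson--Walker (FLRW) solution of a
Horndeski theory with $Q(dt)\ne0$, we show in Appendix \ref{det} that, in a comoving orthonormal frame,
\begin{equation}\label{flrw}
Q=Q(dt)\,(\tau^2-c_T^2|\xi'|^2)^2(\tau^2-c_S^2|\xi'|^2).
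\end{equation}
Here $c_T^2,c_S^2\in\RR$ are the squared speeds of the tensor and scalar modes.

\begin{corollary}\label{cosmo}
Suppose that $c_T^2$ and $c_S^2$ are positive and distinct on a slice of such a solution. Then Theorem \ref{main}
applies to all smooth data, without symmetry, whose $2$-jets are close enough to those of the slice.
\end{corollary}

Our second theorem shows that hyperbolicity cannot be dispensed with.

\begin{theorem}\label{converse}
Let $\Phi$ be an analytic solution of an analytic theory near a point $p\in\Si=\{t=0\}$. Suppose that $Q(dt)\ne0$ at $p$
and that $(j^2\Phi(p),dt)$ is not hyperbolic. Then $p$ has a neighborhood $\Omega_0$ with the following property. For every neighborhood
$\Omega\subset\Omega_0$ of $p$ there are analytic solutions $u_m$ of the linearization of \eqref{E} on $\Omega_0$ such that:

(a) $j^2u_m|_{\Si\cap\Omega_0}\to0$ in every Gevrey class $s>1$, and hence in $C^\infty$;

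(b) $\inf_X\|u_m+\mathcal L_X\Phi\|_{C^{d+2}(\Omega)}\to\infty$, where $X$ ranges over all smooth vector fields vanishing on $\Si$;

(c) each $u_m$ is tangent at $\Phi$ to a curve of analytic solutions of \eqref{E} on $\Omega_0$.
\end{theorem}

Thus no gauge and no loss of derivatives yields a bound for the derivative of the solution with respect to the data.

\begin{remark}
For an analytic theory and an on-shell jet $J$ with $Q(J,dt)\ne0$, we obtain an alternative. If $Q$ is hyperbolic at all
nearby on-shell jets, Proposition \ref{local} gives local existence and uniqueness in a Gevrey class. If not, then by
Remark \ref{realize} $J$ is a limit of jets of solutions to which Theorem \ref{converse} applies. We have not optimized the
Gevrey index. We make no claim in $C^\infty$ about pairs which are stably hyperbolic but not definite.
\end{remark}

\section{Proof of Theorem \ref{main}}

The smooth and Gevrey cases are treated together. In sections \ref{eqs}--\ref{solve} we work in coordinates centered at a
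point of $\Si$, and shrink neighborhoods of the origin without comment.

\subsection{The equations of motion}\label{eqs}
Since $Q(dt)\ne0$, we can fix $0<c_1<c_2<c_3$ such that, at the origin, all complex roots of $Q(\cdot,\xi')$ with
$|\xi'|=1$ satisfy $|\tau|<c_1$. The same then holds at nearby jets. For $a=1,2$ let
$m_a=\operatorname{diag}(-1,c_a^2,\dots,c_a^2)$ and
\[
q_a(\xi)=m_a^{\alpha\beta}\xi_\alpha\xi_\beta,\qquad
\big(G_a(\xi)(h,\varphi)\big)_\mu=m_a^{\alpha\beta}\big(\xi_\alpha h_{\beta\mu}-\tfrac12\xi_\mu h_{\alpha\beta}\big).
\]
Substitution gives $G_aR=q_aI$. The gauge condition is $H=0$, where
\[
H=H[\Phi]=G_1(\pa)\Phi,\qquad\text{that is,}\qquad H_\mu=g_{\mu\nu}\,m_1^{\alpha\beta}\,\Ga^\nu_{\alpha\beta}(g).
\]
Note that $H$ is linear in $\Phi$. The reduced equations are
\begin{equation}\label{reduced}
E(\Phi)+G_2^T(\pa)H=0 .
\end{equation}
By \eqref{PR} and Lemma \ref{factor}, their principal symbol $\cP=\cP^{\alpha\beta}\xi_\alpha\xi_\beta=P+G_2^TG_1$ satisfies
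\begin{equation}\label{chardet}
\det\cP=q_1^d\,q_2^d\,Q,\qquad \cP R=q_1G_2^T,\qquad R^T\cP=q_2G_1 .
\end{equation}
The three factors $q_1,q_2,Q$ have pairwise disjoint roots $\tau$ for each real $\xi'\ne0$.

\begin{notation}
In this section, $O(Z_1,Z_2,\dots)$ is a linear combination of the components of $Z_1,Z_2,\dots$ with coefficients of class $s$.
For example, \eqref{Noether} reads $R^T(\pa)E=O(E)$.
\end{notation}

\subsection{Initial data}\label{data}
For a local diffeomorphism $\chi$, the condition $H[\chi^*\Phi]=0$ is the semilinear wave equation
\begin{equation}\label{wavemap}
m_1^{\alpha\beta}\big(\pa_\alpha\pa_\beta\chi^\mu+\Ga^\mu_{\rho\sigma}(\chi)\pa_\alpha\chi^\rho\pa_\beta\chi^\sigma\big)=0 .
\end{equation}
We solve it with $\chi=(0,x)$ and $\pa_t\chi=(1,0)$ at $t=0$. The solution has the same class as $\Phi$. Since
$d\chi=I$ on $\Si$, the pull-back does not change $P$ or $Q$ there. By \eqref{wavemap}, the $3$-jet of $\chi$ on $\Si$
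is determined by the $2$-jet of $\Phi$ on $\Si$. The same is therefore true of the $2$-jet of $\chi^*\Phi$.

Applying this to $\Phi_0$, we obtain a field $\Phi_1=\chi^*\Phi_0$ such that $H[\Phi_1]\equiv0$ and \eqref{reduced} holds on
$\Si$. Let $J_0=j^2\Phi_1(0)$. By \eqref{chardet}, $\cP^{00}$ is invertible. Hence, for jets near $J_0$, equation \eqref{reduced} is equivalent to
an equation
\begin{equation}\label{normal}
\pa_t^2\Phi=F(\Phi,\pa_t\Phi,\pa_j\Phi,\pa_j\pa_t\Phi,\pa_i\pa_j\Phi).
\end{equation}

\subsection{Hyperbolicity of the reduced system}
For $|\xi'|=1$, identify the solutions $u(t)$ of the constant coefficient equation $\cP(J;\pa_t,\xi')u=0$ with their data
$(u,u')(0)\in\RR^{2N}$. Then $\pa_t$ acts as a matrix $\fM(J,\xi')$. Its characteristic polynomial is a constant multiple of
$\det\cP(\tau,\xi')$, and its eigenvectors are the $(w,\tau w)$ with $\cP(\tau,\xi')w=0$.

\begin{lemma}\label{symmetrizer}
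If $(J_0,dt)$ is definite, then so is $(J,dt)$ for $J$ near $J_0$. Moreover $\fM(J,\xi')$ is symmetric for an inner product
which depends smoothly on $(J,\xi')$.
\end{lemma}

\begin{proof}
By \eqref{chardet}, the eigenvalues $\pm c_1,\pm c_2$ have algebraic multiplicity $d$. At $\pm c_1$ the kernel of $\cP$ contains $\im R$,
and at $\pm c_2$ the kernel of $\cP^T$ does. So these four eigenvalues are semisimple, for all $J$ near $J_0$.

Let $\mathcal V(J,\xi')$ be the spectral subspace belonging to the roots of $Q$. Every solution satisfies
$q_2(\pa_t,\xi')G_1(\pa_t,\xi')u=0$, and $q_2(\fM,\xi')$ is invertible on $\mathcal V$. Hence solutions in $\mathcal V$ satisfy
$G_1(\pa_t,\xi')u=0$, and so $P(\pa_t,\xi')u=0$. Write $P=P_2\tau^2+P_1\tau+P_0$ and define the symmetric form
\[
\omega(u,v)=u^TP_2v'+u'^TP_2v+u^TP_1v .
\]
For $u,v\in\mathcal V$ we get $\omega(\fM u,v)=u'^TP_2v'-u^TP_0v$. Thus $\fM|_{\mathcal V}$ is $\omega$-symmetric.

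At a real root $\tau$ of $Q$ we have $W=\im R\oplus\ker G_1$, so the eigenspace is
$\ker P\cap\ker G_1\cong\cK(\tau,\xi')$. On it, $\omega$ is the form $\pa_\tau P$ of Definition \ref{hyp}.

Now take $J=J_0$ and fix $\xi'_0$. If an eigenvector $u\in\mathcal V$ had the form $(\fM-\tau)v$, with $\tau$ its eigenvalue and $v\in \mathcal V$, then
$\omega(u,u)=\omega(v,(\fM-\tau)u)=0$, contrary to definiteness. So $\fM(J_0,\xi_0')$ is diagonalizable. Its spectral projections
extend smoothly to nearby $(J,\xi')$ as Riesz projections. On the range of each projection associated with a root of $Q$, one of
$\pm\omega$ stays positive, and we use it as inner product. On the other four ranges $\fM$ is scalar, and we use the Euclidean product.
Declaring the ranges orthogonal gives a smooth symmetrizer near $(J_0,\xi'_0)$. It also shows that the nearby roots are real and of definite
type. A partition of unity on the compact sphere $|\xi'|=1$ finishes the proof.
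\end{proof}

\begin{lemma}\label{cones}
A definite pair is stably hyperbolic. Among on-shell pairs, $s$-admissibility is an open condition. If $(J,\nu)$ is $s$-admissible, so is
$(J,\nu')$ for every $\nu'\in\Ga(J,\nu)$.
\end{lemma}

\begin{proof}
For stable hyperbolicity, the last two assertions follow from the continuity of the cones (Appendix \ref{poly}).

Let $(J,\nu)$ be definite, and let $\xi\ne0$ be a real zero of $Q$. By Lemma \ref{schur}, the lowest order term of $\zeta\mapsto Q(\xi+\zeta)$ is a
multiple of $\det(dP_\xi(\zeta)|_{\cK(\xi)})$. By Appendix \ref{poly}, it has no zero in the connected set $\Ga$. So $dP_\xi(\nu')$ is definite on
$\cK(\xi)$ for all $\nu'\in\Ga$. Together with Lemma \ref{symmetrizer}, this also gives openness.

It remains to see that $\cC$ has interior points. Take $\nu=dt$. If it has none, then $\overline\Ga$ contains $\pm\xi$ for some $\xi=(\tau,\xi')\ne0$, so all roots of
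$\sigma\mapsto Q(\xi+\sigma\,dt)$ vanish. Then $\xi'\ne0$, and we may assume $|\xi'|=1$. The form $\omega$ is definite on $\mathcal V(\xi')$. It is definite of the
opposite sign on $\mathcal V(-\xi')$, because $\pa_\tau P$ is odd in $\xi$. But $\omega$ is non-degenerate on every $\mathcal V$, which is an $\omega$-orthogonal sum of
definite eigenspaces. So its signature is constant on the connected sphere, a contradiction.
\end{proof}

\subsection{Solving the system in $\RR^d$}\label{solve}

\begin{proposition}\label{local}
Near the origin there is a solution of \eqref{E} of class $s$ with the same $2$-jet as $\Phi_0$ on $\Si$. Any two such solutions differ near the
origin by a diffeomorphism of class $s$ which agrees with the identity to first order on $\Si$. The assumption that $\cC$ has interior points is not needed here.
\end{proposition}

\begin{proof}
\emph{Step 1: a first order system.} Let $U=(\Phi,v,w_j,z_{ij})$, with entries in $W$ and $z_{ij}=-z_{ji}$. Consider
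\begin{equation}\label{first}
\begin{aligned}
\pa_t\Phi&=v,& \pa_tv&=F\big(\Phi,v,w_j,\pa_jv,\tfrac12(\pa_iw_j+\pa_jw_i)\big),\\
\pa_tw_j&=\pa_jv+c_3\,\pa_iz_{ij},\qquad& \pa_tz_{ij}&=c_3(\pa_iw_j-\pa_jw_i).
\end{aligned}
\end{equation}
The auxiliary field $z$ is used as in curl cleaning \cite{Dum}. We abbreviate \eqref{first} as $\pa_tU=\fF(U,\pa_xU)$.

Introduce unknowns $U_j$ standing for $\pa_jU$, and put $\bU=(U,U_1,\dots,U_n)$. Let $J(\bU)$ be the jet made of the arguments of $F$ and of the value of $F$ as
$\pa_t^2$-component. It satisfies \eqref{reduced}. The derivatives of $F$ with respect to its second order arguments are $-2(\cP^{00})^{-1}\cP^{0j}$ and
$-(\cP^{00})^{-1}\cP^{ij}$. These expressions define matrices $A^i(J)$ for all $J$ near $J_0$, and $\pa\fF/\pa U_i=A^i(J(\bU))$.

For $|\xi'|=1$, the matrix $A^i\xi_i$ annihilates $\{(\Phi,0,0,z):\xi_iz_{ij}=0\}$ and preserves the complement
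$\{(0,v,w,\xi'\wedge y):y\perp\xi'\}$. This complement contains the invariant subspace $\{(0,v,\xi'u,0)\}$, on which the matrix acts as $\fM$. On the quotient it acts by
$(w^\perp,y)\mapsto c_3(y,w^\perp)$. Since $\pm c_3$ are not eigenvalues of $\fM$, we obtain a decomposition, smooth in $(J,\xi')$,
\begin{equation}\label{blocks}
A^i(J)\xi_i\cong0\oplus\fM(J,\xi')\oplus c_3I\oplus(-c_3I).
\end{equation}

\emph{Step 2: a quasilinear system.} If $s=\infty$, let $\pi$ be the identity on jets. If $s<\infty$, we use that $E$ is a submersion at $J_0$. Indeed, a vector annihilating the
range of $dE$ lies in $\ker P(\xi)=\im R(\xi)$ for all $\xi$ near $dt$. It is then a quadratic form divisible by all these $\xi$, so it is zero. We take the
components of $E$ as part of an analytic coordinate system near $J_0$, and let $\pi$ set them to zero.

With $\tilde A^i=A^i(\pi J(\bU))$, consider
\begin{equation}\label{quasi}
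\pa_tU=\fF(\bU)+\tilde A^i(\pa_iU-U_i),\qquad
\pa_tU_j=\tilde A^i\pa_iU_j+\fF_U(\bU)U_j,
\end{equation}
with $U=(\Phi_1,\pa_t\Phi_1,\pa_j\Phi_1,0)$ and $U_j=\pa_jU$ at $t=0$. If $s=\infty$, this system is symmetrizable by \eqref{blocks} and Lemma \ref{symmetrizer}. If $s<\infty$, its
characteristic roots are real, because $\pi J$ is on shell. It has at most $d^3N$ unknowns, as do the other systems in this proof. Theorem \ref{cauchy} provides a unique local
solution of class $s$.

\emph{Step 3: return to \eqref{E}.} The rows of $\tilde A^i$ belonging to the three linear equations in \eqref{first} are constant. So $U$ satisfies these three equations. They imply that the spatial
exterior derivative of $z$ stays zero, and then that $\pa_t^2z=c_3^2\Delta z$. The data of $z$ vanish, so $z=0$. It follows that $v=\pa_t\Phi$ and $w_j=\pa_j\Phi$.

Put $Z_j=U_j-\pa_jU$. Then $j^2\Phi-J(\bU)=O(Z)$, and hence
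\begin{equation}\label{err}
E(\Phi)+G_2^T(\pa)H=O(Z),\qquad E(J(\bU))=O(Z,\pa H).
\end{equation}
Differentiate the first equation of \eqref{quasi} in $x^j$, subtract it from the second, and use $\pa_iU_j-\pa_jU_i=\pa_iZ_j-\pa_jZ_i$. The result is
\[
\pa_tZ_j=\tilde A^i\pa_iZ_j+\big(\tilde A^i-A^i(J(\bU))\big)\pa_jU_i+\fF_UZ_j+(\pa_j\tilde A^i)Z_i .
\]
The bracket is $O(E(J(\bU)))$. Using \eqref{err} here, and applying \eqref{Noether} to the first equation of \eqref{err}, we find
\begin{equation}\label{sub}
\pa_tZ_j=\tilde A^i\pa_iZ_j+O(Z,\pa H),\qquad q_2(\pa)H=O(\pa_xZ,Z,\pa H).
\end{equation}
At $t=0$ we have $Z=0$ and $j^2\Phi=j^2\Phi_1$, so $H$ and $\pa H$ vanish there.

If $s=\infty$, the bracket vanishes and $\pa H$ is absent from the first equation of \eqref{sub}. So $Z=0$, and then $H=0$. If $s<\infty$, we view \eqref{sub} as a linear homogeneous first order system for
$(Z,\pa H)$. Its symbol is block triangular with real eigenvalues, so Theorem \ref{cauchy} gives $Z=0$ and $H=0$. In both cases $E(\Phi)=0$ by \eqref{err}. The field $(\chi^{-1})^*\Phi$ is the required solution.

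\emph{Step 4: uniqueness.} Put two solutions in the gauge $H=0$ as in section \ref{data}. They still have the same $2$-jet on $\Si$. Both satisfy \eqref{normal}, and their jets are fixed by $\pi$.
So both yield solutions of \eqref{quasi} with the same data, and they coincide.
\end{proof}

\subsection{Causality}\label{causal}
The reduced system propagates at the artificial speeds $c_a$. The true domain of dependence will come from the fact that, by Lemma \ref{cones}, Proposition \ref{local} applies across
every hypersurface with conormal in $\Ga$.

On a development, the cones $\Ga$ and $\operatorname{int}\cC$ form open sets, and $\overline\Ga$ and $\cC$ closed sets, in the cotangent and tangent bundles (Appendix \ref{poly}).
\emph{Timelike} will mean tangent to $\operatorname{int}\cC$. Smooth timelike vector fields exist, by a partition of unity. If a timelike curve runs from $x$ to $y$, then $x\in J^-(y')$ for all $y'$ near $y$.
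We measure lengths in an auxiliary complete Riemannian metric.

Let $t(p)=0$ and $dt\in\Ga_p$. Choose coordinates $(t,x)$ centered at $p$, and $c>0$, such that near $p$ the field $\pa_t$ is timelike and $|dx|\le c\,dt$ on $\cC$. A \emph{diamond} at $p$ is a set
$\Delta=\{2c|t|+|x|<r\}$ with $r$ small. A causal curve through a point of $\Delta$, followed in the direction of decreasing $|t|$, stays in $\Delta$ until it crosses $\{t=0\}$. In particular, the solution of
Proposition \ref{local}, restricted to a diamond, is a globally hyperbolic development of $\cI|_{\Delta\cap\Si}$.

Call an open set $V\subset M$ \emph{full} if it contains each causal segment which has one end in $V$ and the other on $\Si$. For open $O\subset\Si$, let $D(O)$ be the set of points all of whose causal
segments to $\Si$ end in $O$.

\begin{lemma}\label{structure}
Let $M$ be a globally hyperbolic development.

(i) The flow of a timelike vector field maps an open subset of $\RR\times\Si$ diffeomorphically onto $M$. Thus $M=M^-\sqcup\Si\sqcup M^+$ with $M^\pm$ open. Causal curves cross $\Si$ from $M^-$ to $M^+$.

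(ii) For compact $K$, the causal curves in $M\setminus M^-$ which end in $K$ have bounded length, and $J^-(K)\setminus M^-$ is compact. The time reverse also holds.

(iii) An open set $V$ is full if and only if it is a globally hyperbolic development of $\cI|_{V\cap\Si}$. The set $D(O)$ is open and full.

(iv) Each $p\in M^+$ has an open neighborhood $\cU$ with a smooth function $f$ such that $df\in\Ga$ and all sets $\{x\in\cU\setminus M^-:f(x)\le a\}$ are compact.
\end{lemma}

\begin{proof}
(i) Maximal integral curves are inextendible, so each meets $\Si$ once, and it does so transversally. Near $\Si$ we have $M^\pm=\{\pm t>0\}$, and $t$ increases along causal curves.

(ii) If the lengths were unbounded, a limit curve would be past inextendible and contained in the closed set $M\setminus M^-$. But every such curve enters $M^-$. Compactness then follows by taking limits of curves of bounded length.

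(iii) The inextendible causal curves of $V$ are the connected pieces in $V$ of those of $M$. Both conditions say that each such piece meets $\Si$. The complement of $D(O)$ is closed by (ii) and limits of curves. Concatenation of segments shows that $D(O)$ is full.

(iv) Choose a relatively compact open $O\subset\Si$ containing $J^-(p)\cap\Si$, and let $\cU=M^-\cup D(O)$. This set contains the causal past of each of its points. There are no closed causal curves. Splitting curves at $\Si$ and using (ii) shows that
$J^+(K)\cap J^-(K')$ is a compact subset of $\cU$ for compact $K,K'\subset\cU$. By Theorem \ref{BS}, there are a complete Riemannian metric $h$ on $\cU$ and a smooth $f$ with $df(v)\ge|v|_h$ on $\cC$. In particular $df\in\Ga$.

Let $y_m\in O$ converge to $y\in\Si\setminus O$. A timelike curve ending at $y$ lies in $M^-$ and leaves every compact subset of $\cU$, so $f\to\infty$ along it. Each of its points lies in $J^-(y_m)$ for large $m$. Hence $f(y_m)\to\infty$, and
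$f|_O$ has compact sublevel sets. Every $x\in\cU\setminus M^-$ is reached by a causal curve from $O$. If $f(x)\le a$, then $x$ is thus within $h$-distance $a-\min_Of$ of the compact set $O\cap\{f\le a\}$. Completeness of $h$ gives the claim.
\end{proof}

\subsection{Existence and causality of the maximal development}
Two local isometries of a connected manifold coincide if they agree to first order at one point. A linear isometry which fixes $T\Si$ is either the identity or a reflection sending $dt$ to $-dt$, and the latter does not preserve $\Ga$. Each component of a full set meets $\Si$.
Consequently, \emph{a full set carries at most one morphism into a given development}.

\begin{proposition}\label{overlap}
Let $M$ and $M'$ be globally hyperbolic developments of $\cI|_O$ and $\cI|_{O'}$. There is a largest full set $V\subset M$ which carries a morphism $\psi$ into $M'$. It satisfies $V\cap\Si=O\cap O'$. The map $\psi$ is injective, has full image, and has closed graph in $M\times M'$.
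\end{proposition}

\begin{proof}
Unions and finite intersections of full sets are full. So all the morphisms in question agree on overlaps, and define $\psi$ on the union $V$ of their domains. By Proposition \ref{local}, $V$ contains a diamond at each point of $O\cap O'$. Pull back a timelike
vector field from $M'$ to $V$. In the two flow parametrizations of Lemma \ref{structure}(i), $\psi$ is an inclusion. Hence it is injective, and its image is full by Lemma \ref{structure}(iii).

Let $\mathcal B$ be the set of $(p,p')$ in the closure of the graph with $p\notin V$. It is closed, and we must show that it is empty.

\emph{Step 1: an earliest point of $\mathcal B$.} Let $x_m\in V$, $x_m\to p$ and $\psi(x_m)\to p'$. The set $K'=\{p'\}\cup\{\psi(x_m)\}$ is compact.
Suppose that $p\in\Si$. The flow lines through $x_m$ meet $\Si$ at points $y_m\to p$. In $M'$ these points are causally related to $K'$, so they lie in a compact subset of $O'$. Hence $p\in O\cap O'\subset V$. In the same way, $p'\in\Si$ implies $p'\in\psi(V)$, and so $p\in V$.

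Thus $\mathcal B\subset(M^+\times M'^+)\cup(M^-\times M'^-)$. Suppose that it meets the first set; the other case is the time reverse. Apply Lemma \ref{structure}(iv) to both entries of such a point, obtaining $(\cU,f)$ and $(\cU',f')$. Then $f+f'$ attains its minimum over
$\mathcal B\cap((\cU\setminus M^-)\times(\cU'\setminus M'^-))$. From now on $(p,p')$ is a minimum point, with $x_m$ and $K'$ as above.

\emph{Step 2: $\psi$ extends to a neighborhood of $p$ as a map.} Let $\gamma:[-\delta,0]\to M^+$ be a short geodesic of $g$ which is timelike in our sense and ends at $p$. For $\sigma<0$ and large $m$ we have $\gamma(\sigma)\in J^-(x_m)$. By fullness, $\gamma(\sigma)$ and a causal curve from it to $x_m$ lie in $V$.
So $\psi\circ\gamma|_{[-\delta,\sigma]}$ can be prolonged to a causal curve ending in $K'$, and its length is bounded independently of $\sigma$. The geodesic $\psi\circ\gamma$ therefore converges as $\sigma\to0$. It then extends as a geodesic past $\sigma=0$ \cite[Ch.~5, Lemma 8]{ON}.
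With $o=\gamma(-\delta)$, the map
\[
\tilde\psi=\exp_{\psi(o)}\circ\,d\psi_o\circ\exp_o^{-1}
\]
is thus defined and of class $s$ near $p$. For $x\in V$ near $p$, the geodesic from $o$ to $x$ is timelike and lies in $M^+$, so it lies in $V$. Hence $\tilde\psi=\psi$ on $V$ near $p$. In particular $\tilde\psi(p)=p'$, and $d\tilde\psi_p$ is an isometry.

\emph{Step 3: $\psi$ extends as a morphism.} Let $T=f+f'\circ\tilde\psi$. We have $d(f'\circ\tilde\psi)\in\Ga$ at $x_m$ for large $m$, so $dT_p\in\Ga_p+\overline\Ga_p\subset\Ga_p$. If $x\in\pa V$ is near $p$, then $(x,\tilde\psi(x))\in\mathcal B$, so $T(x)\ge T(p)$.

In coordinates $y$ centered at $p$, put $t=dT_p(y)+b|y|^2$, with $b$ so large that $T-T(p)\le t$ near $p$. Let $\Delta\subset M^+$ be a diamond for $t$. The connected set $\Delta^-=\Delta\cap\{t<0\}$ misses $\pa V$ and contains points of $\gamma$. So $\Delta^-\subset V$.
It follows that $\tilde\psi^*\Phi'$ and $\Phi$ agree to infinite order on $\{t=0\}$. By Lemma \ref{cones} and Proposition \ref{local}, after shrinking $\Delta$ there is $\psi_1:\Delta\to M'$ with $\psi_1^*\Phi'=\Phi$, which agrees with $\tilde\psi$ to first order at $p$.

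The isometries $\psi_1$ and $\psi$ agree along all geodesics which enter $\Delta^-$ from $p$, and hence on an open set. By fullness, the $t$-lines join each point of $V\cap\Delta$ to $\Delta^-$ inside $V\cap\Delta$. So $V\cap\Delta$ is connected, and $\psi_1=\psi$ on it. By continuity of the cones, $\psi_1$ preserves $\Ga$ on all of $\Delta$.

Finally, $V\cup\Delta$ is full: a past-directed causal curve from a point of $\Delta$ stays in $\Delta$ until it is in $\Delta^-\subset V$. This contradicts the maximality of $V$.
\end{proof}

We now glue. Consider all globally hyperbolic developments $M_a$ of restrictions of $\cI$ to open subsets of $\Si$. By Lemma \ref{structure}(i), their isomorphism classes form a set. Let $M$ be their disjoint union, with points identified by the maps $\psi_{ab}$ of Proposition \ref{overlap}.
Inverses and compositions of these maps are morphisms on full sets, so by maximality this is an equivalence relation.

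Each $M_a$ is an open subset of $M$, and $M$ is Hausdorff because the graphs are closed. It contains all of $\Si$, by Proposition \ref{local}. It carries a solution $\Phi$ and cones $\Ga$. Each component meets $\Si$ and has a Lorentzian metric, so $M$ is second countable \cite[Appendix]{Ger}.
An inextendible causal curve of $M$ contains an inextendible causal curve of some $M_a$, so it meets $\Si$. It does so only once, since it crosses from $\bigcup M_a^-$ to $\bigcup M_a^+$, and these open sets are disjoint.

Thus $M$ is a globally hyperbolic development which contains all the others. Its uniqueness follows from the uniqueness of morphisms. This proves 1). For 2), $D(O)$ is a neighborhood of $J^-(p)\cap J^+(\Si)$ and a globally hyperbolic development of $\cI|_O=\cI'|_O$. It is therefore one of the pieces from which the maximal development of $\cI'$ was built. \qed

\section{Proof of Theorem \ref{converse}}

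Take $p=0$. After a linear change of $x$, we have $Q(\tau,e_1)=0$ at the origin for some $\tau$ with $\operatorname{Im}\tau<0$. Sections \ref{eqs} and \ref{data} only used $Q(dt)\ne0$, so we may assume $H[\Phi]=0$. Let $\dot E$ be the linearization of $E$ at $\Phi$, and consider
\begin{equation}\label{lin}
\dot Eu+G_2^T(\pa)H[u]=0 .
\end{equation}
By the linearization of \eqref{Noether}, $H[u]$ solves a homogeneous wave equation. So if $H[u]=\pa_tH[u]=0$ on $\Si$, then $H[u]=0$ and $\dot Eu=0$. In this section $O(\cdot)$ has its usual meaning, constants do not depend on the large parameter $\la$, and $|x|=\max|x^j|$.

\emph{Step 1: the constraints.} Write the data as $(u,\pa_tu)=(y_0,\pa_1y_1)$, and let $y=(y_0,y_1)$. Define
\[
\mathfrak c\,y=(\pa_1H[u],\pa_tH[u])|_{t=0},
\]
where $\pa_t^2u$ is eliminated by \eqref{lin}. This is a second order operator. At the origin, the coefficient $\mathfrak c_0$ of $\pa_1^2y$ sends an eigenvector $(w,\sigma w)$ of $\fM(e_1)$ to $(h,\sigma h)$, where $h=G_1(\sigma,e_1)w$.

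For $\sigma=\pm c_2$, the kernel of $\cP$ has dimension $d$ by \eqref{chardet}. The map $G_1$ is injective on it, since $Q\ne0$ and $q_1\ne0$ there. So $\mathfrak c_0$ is onto $\RR^{2d}$, and we fix a real right inverse $\Lambda$. For $\sigma=\tau$, \eqref{chardet} gives an eigenvector $\mathbf e=(w,\tau w)$ with $G_1w=0$. Thus $\mathfrak c_0\mathbf e=0$.

We seek a holomorphic solution of $\mathfrak c\,y=0$ of the form
\[
y=(i\la)^{-1}(1+ix^1/\delta)^2e^{i\la x^1}\mathbf e+\Lambda\eta .
\]
Near the origin this is a second order system $(\pa_1^2+\cdots)\eta=\la e^{i\la x^1}b(x,\la)$ of Kovalevskaya type in $x^1$. Here $b$ is a polynomial in $1/\la$, and $b(0,\la)=O(1/\la)$ because $\mathfrak c_0\mathbf e=0$.

Let $Y(x,\sigma)$ solve the homogeneous system with $Y=0$ and $\pa_1Y=b$ on $\{x^1=\sigma\}$. By the linear Cauchy--Kovalevskaya theorem, $Y$ is holomorphic and bounded uniformly in $\la$ on a polydisc which does not depend on $\delta$. Fix $\delta$ less than half its radius, and put
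\[
\eta(x)=\la\int_{i\delta}^{x^1}e^{i\la\sigma}Y(x,\sigma)\,d\sigma .
\]
Then $\mathfrak c\,y=0$. Moreover $y$ and $\pa y$ vanish on $\{x^1=i\delta\}$, and hence so does $H[u]$. Therefore $H[u]=\pa_tH[u]=0$ on $\Si$.

For $|x|\le\delta/2$ we have $\operatorname{Im}(\sigma-x^1)\ge|\sigma-x^1|/3$ on the segment of integration. This gives $|\eta|+|\pa\eta|\le C|e^{i\la x^1}|$. Also $Y$ and $\pa_xY$ are $O(|\sigma|+1/\la)$ at $x=0$, so $\eta(0)$ and $\pa\eta(0)$ are $O(1/\la)$.

\emph{Step 2: an upper bound.} Let $u$ solve \eqref{lin} with these data. It is holomorphic on a polydisc of radius $3\rho_1<\delta/2$ independent of $\la$, and $\dot Eu=0$. Written in first order form, \eqref{lin} gives for $a=e^{-i\la x^1}(u,\pa_tu,\pa_xu)$ an equation
\begin{equation}\label{amp}
\pa_ta=i\la B^1a+B^j\pa_ja+B^0a,
\end{equation}
where the $B^\alpha$ are holomorphic and independent of $\la$. By Step 1, $a(0,\cdot)$ is bounded and $a(0,0)=\mathbf e_*+O(1/\la)$. Here $\mathbf e_*=(0,\tau w,w,0,\dots,0)$ satisfies $B^1(0)\mathbf e_*=\tau\mathbf e_*$.

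Let $\Pi_+$ be the spectral projection of $B=iB^1(0)$ for the eigenvalues with positive real part, and let $4\kappa$ be the least of these real parts. Put $\Pi_-=I-\Pi_+$. Note that $\Pi_+\mathbf e_*=\mathbf e_*$. Choose a norm such that $|a|=|\Pi_+a|+|\Pi_-a|$ and, for $\sigma\ge0$,
\[
|e^{\sigma B}\Pi_+a|\ge e^{3\kappa\sigma}|\Pi_+a|,\qquad|e^{\sigma B}\Pi_-a|\le e^{\kappa\sigma}|\Pi_-a| .
\]
For $a=\sum a_\alpha x^\alpha$ let $\|a\|_\rho=\sum|a_\alpha|\rho^{|\alpha|}$. These norms are submultiplicative, and $\sum_j\|\pa_ja\|_\rho=\pa_\rho\|a\|_\rho$. For a large constant $C_0$, \eqref{amp} thus gives
$\frac{d}{dt}\|a\|_{2\rho_1-C_0t}\le C_1\la\|a\|_{2\rho_1-C_0t}$. Hence
\begin{equation}\label{upper}
\|a(t)\|_{\rho_1}\le Ce^{C_1\la t},\qquad0\le t\le\rho_1/C_0 .
\end{equation}

\emph{Step 3: a lower bound.} Let $0<r\le e^{-2}\rho_1$ be given. Take $\rho\le r$ small, $T=\rho^2$ and $\mu=\lceil2C_1\la T\rceil$. Let $a_\mu$ be the Taylor polynomial of $a$ in $x$ of degree $\mu$. By \eqref{upper}, for $0\le t\le T$,
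\begin{equation}\label{tail}
\|a-a_\mu\|_r+\rho\,\pa_\rho\|a-a_\mu\|_\rho\le Ce^{-\mu}e^{C_1\la T}=o(1)\qquad(\la\to\infty).
\end{equation}
So $\pa_\rho\|a\|_\rho\le(\mu/\rho)\|a\|_\rho+o(1)$. Since also $\|B^1(t,\cdot)-B^1(0)\|_\rho\le C\rho$, we get
\[
\|\pa_ta-\la Ba\|_\rho\le C(\la\rho+\rho^{-1})\|a\|_\rho+o(1)\le\kappa\la\|a\|_\rho+o(1),
\]
if first $\rho$ is small and then $\la$ is large. Therefore $\theta=\|\Pi_+a\|_\rho-\|\Pi_-a\|_\rho$ satisfies $\theta'\ge2\kappa\la\theta-o(1)$ almost everywhere. Initially $\theta\ge|\mathbf e_*|-O(\rho+1/\la)\ge|\mathbf e_*|/2$. It follows that
$\|a(T)\|_\rho\ge\frac14|\mathbf e_*|e^{2\kappa\la T}$.

Cauchy's estimates, and Bernstein's inequality for the growth of polynomials off an interval in each variable, give
\[
\|a_\mu\|_\rho\le(\mu+1)^ne^{n\mu\rho/r}\sup_{[-r,r]^n}|a_\mu| .
\]
We require in addition that $4nC_1\rho\le\kappa r$. Using \eqref{tail} again, we conclude that for large $\la$
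\begin{equation}\label{lower}
\sup_{x\in[-r,r]^n}|(u,\pa u)(T,x)|\ge e^{\kappa\la T}.
\end{equation}

\emph{Step 4: proof of (a) and (b).} On real points of $\Si$, the $2$-jet of $u$ is $e^{i\la x^1}$ times a holomorphic function of size $O(\la)$. Its Gevrey norm of order $s$ is thus $O(\exp(C\la^{1/s}))$. Let $u_m$ be the real or imaginary part of $e^{-\la/\log\la}u$ with $\la=m$, whichever is larger in \eqref{lower}. Then (a) holds, while the $C^1$ norm of $u_m$ on $[0,r]\times[-r,r]^n$ tends to infinity.

Let $\tilde u=u_m+\mathcal L_X\Phi$, with $X=0$ on $\Si$. Since $H[u_m]=0$, the one-form $X^\flat$ solves $H[\mathcal L_X\Phi]=H[\tilde u]$. This is a wave equation with principal part $q_1(\pa)$. Its data are determined by $X=0$ and $R(dt)\pa_tX^\flat=\tilde u-u_m$ on $\Si$.
Energy estimates and Sobolev embedding bound $X$ in $C^2(\Omega')$, for a neighborhood $\Omega'$ of $0$ which depends only on $\Omega$. Hence
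\[
\|u_m\|_{C^1(\Omega')}\le C\big(\|\tilde u\|_{C^{d+2}(\Omega)}+\|u_m|_\Si\|_{C^{d+2}(\Si\cap\Omega)}\big).
\]
Choosing $r$ with $[0,r]\times[-r,r]^n\subset\Omega'$ gives (b).

\emph{Step 5: proof of (c).} Let $y^{(m)}$ be the function $y$ belonging to $u_m$. Add $(y_0,\pa_1y_1)$ to the Cauchy data of $\Phi$, where now $y=\varepsilon y^{(m)}+\Lambda\eta$. Impose $\pa_1H=\pa_tH=0$ on $\Si$, with $\pa_t^2\Phi$ eliminated by \eqref{normal}.
Since $\mathfrak c_0\Lambda=I$, these equations can be solved for $\pa_1^2\eta$. We integrate them by the Cauchy--Kovalevskaya theorem, with $\eta=\pa_1\eta=0$ on $\{x^1=0\}$. There $H=H[\Phi]+\varepsilon H[u_m]=0$. So $H=\pa_tH=0$ on $\Si$.

Next we solve \eqref{normal} with these data. By \eqref{Noether} the solution $\Phi_\varepsilon$ has $H=0$, so it solves \eqref{E}. For small $\varepsilon$, the function $\varepsilon y^{(m)}$ is small on a fixed polydisc, so both applications of the theorem work on a neighborhood $\Omega_0$ which does not depend on $m$. Finally, $\Phi_\varepsilon$ is analytic in $\varepsilon$, and uniqueness for the linearized problems gives $\pa_\varepsilon\Phi_\varepsilon|_{\varepsilon=0}=u_m$. \qed

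\begin{remark}\label{realize}
In an analytic theory, every on-shell jet $J$ with $Q(J,dt)\neq0$ is the jet of an analytic solution. Take a polynomial field with this jet and put it in the gauge $H=0$. Apply Step 5 to it with $\varepsilon=0$; the surjectivity of $\mathfrak c_0$ only used $Q(dt)\ne0$. The constraints already hold at the origin, so $\pa_1^2\eta(0)=0$ and the jet at the origin is unchanged.
\end{remark}

\appendix

\section{Tools of hyperbolic systems}

This appendix records the known results used above.

\subsection{Hyperbolic polynomials}\label{poly}
Let a homogeneous polynomial $Q$ be hyperbolic with respect to $\nu$, and let $\ell(\xi)$ be the smallest root of $\sigma\mapsto Q(\xi-\sigma\nu)$. By G\aa rding \cite{Gar}, $\Ga=\{\ell>0\}$ is an open convex cone, $\overline\Ga=\{\ell\ge0\}$, and $Q$ is hyperbolic with respect to every element of $\Ga$.
For real $\xi$, the lowest order non-zero homogeneous term of $\zeta\mapsto Q(\xi+\zeta)$ has no zero in $\Ga$ \cite[Lemma 8.7.2]{Horm}.

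By duality, $\Ga$ consists of the covectors positive on $\cC\setminus0$, and $\operatorname{int}\cC$ consists of the vectors positive on $\overline\Ga\setminus0$. The function $\ell$ is continuous in $\xi$ and in the coefficients of $Q$. In a continuous family of hyperbolic polynomials, the cones $\Ga$ and $\operatorname{int}\cC$ therefore form open sets, and $\overline\Ga$ and $\cC$ form closed sets.

\subsection{The Cauchy problem}
A function is Gevrey of order $s$ if locally $|\pa^\alpha u|\le C^{|\alpha|+1}|\alpha|!^s$. This class is preserved by composition, by the implicit function theorem, and by solving ordinary differential equations.

\begin{theorem}\label{cauchy}
Consider the $m\times m$ system $\pa_tU=A^j(t,x,U)\pa_jU+B(t,x,U)$, with coefficients of class $s$ near $(0,0,U_0(0))$ and data $U_0$ of class $s$. Assume that near this point one of the following holds:

(i) $s=\infty$, and $A^j\xi_j$ is symmetric for an inner product which depends smoothly on $(t,x,U)$ and on $\xi'\in S^{n-1}$;

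(ii) $1<s<m/(m-1)$, and $A^j\xi_j$ has real eigenvalues for all real $\xi'$.

Then there is a solution of class $s$ near the origin, and any two such solutions agree near the origin.
\end{theorem}

In case (i), see \cite[Ch.~5]{Tay} for existence and \cite{Rau,Met14} for local uniqueness. Case (ii) is due to Bronshtein \cite{Bro} for linear equations and to Kajitani \cite{Kaj} in the nonlinear case. It takes the place of the Leray--Ohya theorem used in \cite{Dis}, since $Q$ need not split into strictly hyperbolic factors.

\subsection{Cone fields}
Let $\cC\subset TM$ be closed, with fibers that are non-zero convex cones containing no line. By the Arzel\`a--Ascoli theorem and convexity, unit speed causal curves through a compact set have a subsequence which converges locally uniformly to a (possibly constant) causal curve. The limit is inextendible in each direction in which the lengths tend to infinity. See \cite{BS} for this and for the next result, which is Theorem 3 there.

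\begin{theorem}[Bernard--Suhr]\label{BS}
Suppose that there are no closed causal curves, and that $J^+(K)\cap J^-(K')$ is compact for all compact $K,K'$. Then there are a complete Riemannian metric $h$ and a smooth function $f$ with $df(v)\ge|v|_h$ for all $v\in\cC$.
\end{theorem}

\section{The characteristic determinant}\label{det}

\begin{lemma}\label{factor}
Formula \eqref{defQ} defines a homogeneous polynomial of degree $2(N-2d)$, and $\det(P+G_2^TG_1)=q_1^dq_2^dQ$.
\end{lemma}

\begin{proof}
By \eqref{PR}, $P$ is a bilinear form on $W/\im R$. Two choices of the $w_a$ give bases of this quotient which differ by a matrix of determinant one. So $Q$ is well defined and holomorphic on $\CC^d\setminus0$. If $\xi$ is replaced by $c\xi$, we may replace $w_1$ by $c^{-d}w_1$. Hence $Q$ is homogeneous of degree $2(N-d)-2d$. By Hartogs' theorem it is entire, and therefore a polynomial.

Where $q_1\ne0$, we can take $w_a\in\ker G_1$. Then $R^T\cP w_a=0$, so the form $\cP$ is block triangular in the basis $(R,w_a)$. Its diagonal blocks are $R^T\cP R=q_1q_2I$ and $\langle Pw_a,w_b\rangle$. This gives the identity on a dense set, and hence everywhere.
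\end{proof}

\begin{lemma}\label{schur}
Let $\xi\ne0$ be real and $m=\dim\cK(\xi)$. There is $c\ne0$ such that
\[
Q(\xi+\zeta)=c\det\big(dP_\xi(\zeta)|_{\cK(\xi)}\big)+O(|\zeta|^{m+1}).
\]
In particular, condition (i) of Definition \ref{hyp} holds at every simple root.
\end{lemma}

\begin{proof}
Write $W=\im R(\xi)\oplus W_0\oplus W_1$, where $\ker P(\xi)=\im R(\xi)\oplus W_0$. For small $\zeta$, $Q(\xi+\zeta)$ is a non-vanishing smooth multiple of the determinant of the form $P(\xi+\zeta)$ on $W_0\oplus W_1$. The $W_1$ block is invertible, and its Schur complement is $dP_\xi(\zeta)|_{W_0}+O(|\zeta|^2)$. This proves the expansion. At a simple root it forces $m=1$ and $dP_\xi(\nu)|_{\cK(\xi)}\ne0$.
\end{proof}

\begin{proof}[Proof of \eqref{flrw} and Corollary \ref{cosmo}]
At an FLRW jet, $P$ is $O(3)$-equivariant, so we may take $\xi=(\tau,\zeta,0,0)$. This covector is fixed by the group $O(2)$ acting on $(x^2,x^3)$. Write $W=W_T\oplus W'$, where $W_T$ is the plane of traceless tensors in $(x^2,x^3)$ and $W'$ is its invariant complement. The representation $W_T$ is absolutely irreducible and does not occur in $W'$, and $\im R\subset W'$.
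By Schur's lemma, $P$ is block diagonal and equals a scalar $q_T(\tau,\zeta)$ on $W_T$.

Hence $Q=q_T^2q_S$, where $q_S$ is defined by \eqref{defQ} on $W'$. As in Lemma \ref{factor}, $q_S$ is a polynomial, here of degree two. The reflection $x^1\mapsto-x^1$ shows that $q_T$ and $q_S$ are even in $\zeta$. This proves \eqref{flrw}.

If $c_T^2$ and $c_S^2$ are positive and distinct, then all roots are real, and those of $q_S$ are simple roots of $Q$. At a root of $q_T$ we have $\cK=W_T$, and the form in Definition \ref{hyp} is the non-zero scalar $\pa_\tau q_T$. So $(J,dt)$ is definite, and Lemma \ref{symmetrizer} extends this to nearby jets.
\end{proof}

\end{document}
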